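\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exa}[subsubsection]{Example}

\newcommand{\on}{\operatorname}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bpsi}{\bar\psi}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ram}{\mathrm{ram}}
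\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\hw}{hw}

\begin{document}

\title{The Deligne--Milnor formula for epsilon factors in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an isolated singularity of the special fiber of a regular scheme over the integers of a $p$-adic field, with $p$ odd. We prove that the local epsilon factor of its vanishing cycles is given by a quadratic Gauss sum on the Milnor algebra, in every dimension and for arbitrary wild ramification. This refines the Deligne--Milnor formula, which computes only the conductor. It also gives the local root number of the Jacobian of any curve having a regular model with reduced special fiber. The main new ingredient is a Thom--Sebastiani theorem for the suspension $f\mapsto f+z^2$ in mixed characteristic.
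\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the \emph{sign} in the functional equation of an arithmetic scheme. The formulas of Deligne--Milnor and Bloch express the conductor in terms of coherent sheaves. We do the same for the whole local epsilon factor, when the singularities are isolated and the residue characteristic is odd.

\ssec{From conductors to epsilon factors}

\sssec{}
Let $K$ be a finite extension of $\bbQ_p$, with ring of integers $\OO$, uniformizer $\pi$ and residue field $k$ of cardinality $q$. Put $S=\on{Spec}\OO$, and $\Lambda=\overline{\bbQ}_\ell$ for a prime $\ell\ne p$.

Let $X$ be a regular flat $S$-scheme of finite type and relative dimension $n-1$, which is smooth except at a $k$-rational point $x$ of the special fiber. The vanishing cycles at $x$ sit in degree $n-1$, where they form a Galois representation $\Phi_x$. Let $\mu$ be the length of $\underline{\on{Ext}}^1(\Omega^1_{X/S},\OO_X)_x$. The following result was conjectured by Deligne in \cite[Expos\'e XVI]{sga7}.

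\begin{thm}[Beraldo--Pippi, \cite{bp24}]\label{thm:DM}
The total dimension $\dimtot\Phi_x=\dim\Phi_x+\on{Sw}\Phi_x$ equals $\mu$.
\end{thm}

The unipotent case was obtained earlier in \cite{bp22}. The same authors have since proved Bloch's conductor formula \cite{bl87} for all regular schemes \cite{bp25}.

\sssec{}
The invariant of $\Phi_x$ that enters functional equations is the Langlands--Deligne constant $\eps_0(\Phi_x)$. The total dimension accounts for its absolute value and leaves the root number undetermined. Is $\eps_0(\Phi_x)$ itself given by the coherent geometry of the singularity? The closest known results are the following.

\begin{itemize}
\item In equal characteristic, Takeuchi \cite{ta20} gives a positive answer, in terms of the residue form on the Milnor algebra. His proof relies on the continuity of epsilon factors in families, which he establishes in equal characteristic.
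\item In even relative dimension, the middle cohomology is orthogonal, so its root number is governed by a Stiefel--Whitney class \cite{de76}. Saito \cite{sa12} conjectures a comparison of this class with de Rham cohomology, extending a formula of Serre \cite{se84}. He proves it in several cases, including hypersurfaces (for large $\ell$) and models with ordinary double points.
\item In odd relative dimension, the middle cohomology is symplectic and Deligne's theorem does not apply. Formulas are known for elliptic curves \cite{ro96,ko02}, for abelian varieties under tameness hypotheses \cite{bi17}, and for certain wildly ramified hyperelliptic curves \cite{bi21,me21}. We know of no general formula in mixed characteristic.
\end{itemize}

\ssec{The formula}

\sssec{}
From now on $p$ is odd. Fix a character $\psi:K\to\Lambda^\times$ which is trivial on $\OO$ and nontrivial on $\pi^{-1}\OO$. Let $\kappa$ be the quadratic character of $k^\times$, and put
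$$
\bpsi(a)=\psi(a/\pi)\quad(a\in k),\qquad g=\sum_{a\in k}\bpsi(a^2).
$$
Thus $g^2=\kappa(-1)q$.

\sssec{}\label{sssec:def-G}
Let $\OO\{x\}$ be the henselization of $\OO[x_1,\dots,x_n]$ at $\fm=(\pi,x_1,\dots,x_n)$. As $X$ is regular but not smooth at $x$, its henselization there is defined by an equation $f\in\OO\{x\}$ with $f\equiv\pi \bmod \fm^2$. The \emph{Milnor algebra}
$$
J=\OO\{x\}/(f,\partial_1f,\dots,\partial_nf)
$$
has length $\mu$. Choose a square matrix $C$ such that
$$
(f,\partial_1f,\dots,\partial_nf)^{\mathsf T}=C\cdot(\pi,x_1,\dots,x_n)^{\mathsf T}.
$$
The class $\delta\in J$ of $\det C$ does not depend on $C$, and it generates the socle of $J$. Choose an $\OO$-linear map $\lambda:J\to K/\OO$ with $\lambda(\delta)=\pi^{-1}$, and set
$$
\GG(f)=\sum_{a\in J}\psi\bigl(\lambda(a^2)\bigr).
$$
This sum is independent of $\lambda$ and equals $\pm g^{\mu}$, see Lemma \ref{lem:gauss}. The quadratic form $\lambda(a^2)$ is the mixed characteristic analogue of the form of Eisenbud--Levine and Khimshiashvili \cite{el77}.

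\begin{mainthm}\label{thmA}
In the above situation, we have
$$
\eps_0(\Phi_x)=\kappa(2)^{n\mu}\,(-g)^{(n-1)\mu}\,\GG(f).
$$
\end{mainthm}

This has the same shape as Takeuchi's formula. The factor $-2$ appearing there in place of $2$ reflects the sign convention for $f$.

\sssec{}
Here is the global form. Let $X$ be regular, proper and flat over $S$, purely of relative dimension $n-1$, and smooth outside a finite set $Z$ of points of the special fiber. For $x\in Z$, let $\eps_x$ be the right-hand side of Theorem \ref{thmA}, computed over the unramified extension of $K$ with residue field $k(x)$. Write $\Fr$ for the geometric Frobenius and $H^*$ for the alternating sum of the cohomology groups.

\begin{mainthm}\label{thmB}
We have
$$
\eps_0\bigl(H^*(X_{\bar K},\Lambda)\bigr)=\det\bigl(-\Fr\mid H^*(X_{\bar k},\Lambda)\bigr)\prod_{x\in Z}\eps_x^{(-1)^{n-1}}.
$$
If $X_K$ is a geometrically connected curve and $X_k$ has $c$ irreducible components, then the local root number of the Jacobian of $X_K$ is
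$$
(-1)^{c-1}\prod_{x\in Z}\on{sign}(\eps_x).
$$
\end{mainthm}

For a regular model of a curve, $Z$ is finite exactly when the special fiber is reduced.

\begin{exa}
Take $K=\bbQ_3$ and the wildly ramified elliptic curve $y^2=x^3+3a$, with $a\in\bbZ_3^\times$. With $\pi=3a$ and $f=\pi+x^3-y^2$, we find that $J=\bbZ_3[x]/(x^3+\pi,x^5)$, $\mu=5$ and $\delta=-6x=2x^4/a$. The ideal $(x^3)$ is isotropic, with orthogonal $(x^2)$. Hence $\GG(f)=9\kappa(2a)g$ and $\eps_0(\Phi_x)=-\kappa(a)3^5$. The root number is $-\kappa(a)$.
\end{exa}

\begin{rem}
We use Theorem \ref{thm:DM} as an input. We do not treat $p=2$, nor non-isolated singularities.
\end{rem}

\ssec{Suspension}

\sssec{}
Write $\Phi(f)$ for $\Phi_x$. The substance of Theorem \ref{thmA} lies in odd relative dimension. We pass from there to even relative dimension by means of the following result.

\begin{mainthm}\label{thmC}
The semisimplification of $\Phi(f+z^2)$ is obtained from that of $\Phi(f)$ by an explicit operator $\Sigma$, defined in Section \ref{sssec:def-Sigma}. The two representations have the same total dimension, and
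$$
\eps_0\bigl(\Phi(f+z^2)\bigr)=(-g)^{\dimtot\Phi(f)}\,\eps_0\bigl(\Phi(f)\bigr).
$$
\end{mainthm}

In equal characteristic, such a statement follows from the Thom--Sebastiani theorem of Deligne, Fu and Illusie \cite{fu11,il17} together with Laumon's local Fourier transform \cite{la87}. These rest on the addition law of the affine line, which $S$ does not have.

\sssec{}
Our substitute is an adjunction. Following To\"en--Vezzosi \cite{tv22} and Beraldo--Pippi, we probe $X$ by multiplying it over $S$ with another regular scheme. If $f$ and $f'$ are the two equations, then the singularity of the product is controlled by the hypersurface $f+\beta f'=0$ near $\beta=-1$. This is the Cayley trick, used for categories of singularities by Orlov \cite{or06}. On that hypersurface, a square can be moved from $f$ to $f'$. Taking for $f'$ an Eisenstein polynomial $E$, we recover every Frobenius trace on $\Phi(f+z^2)$ from $\Phi(f)$ and the curves $z^2=E(y)$. These curves can be analyzed by hand.

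\ssec{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects facts on local constants and Gauss sums.
\item Section \ref{sec:Sigma} constructs $\Sigma$ and computes its effect on epsilon factors.
\item Section \ref{sec:susp} proves Theorem \ref{thmC}.
\item Section \ref{sec:final} treats even relative dimension and deduces Theorems \ref{thmA} and \ref{thmB}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\ssec{Local constants}

\sssec{}
Geometric Frobenius elements of the Weil group $W_K$ have degree $1$, and they correspond to uniformizers under class field theory. We write $K_m$ for the unramified extension of degree $m$, and $\omega_d$ for the quadratic character attached to $\sqrt d$.

Let $R(K)$ be the Grothendieck group of $\ell$-adic representations of $W_K$. Inertia acts on an irreducible representation through a finite quotient, and a class is determined by the traces of the elements of positive degree. Sorting irreducible constituents, we write $V=V^{\ur}+V^{\ram}$, and we put
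$$
t(V)=\tr(\Fr\mid V^{\ur}),\qquad \langle V,V'\rangle=q\,t(V\otimes V')-(q-1)\,t(V)\,t(V').
$$

\sssec{}\label{sssec:eps}
For $F/K$ finite, we use the character $\psi_F=\psi\circ\Tr_{F/K}$ and the measure giving $\OO_F$ volume $1$. Recall that $\eps_0(V)=\eps(V)\det(-\Fr\mid V^{I_K})$. For a character $\theta$ of $k^\times$, let $\tau(\theta)=\sum_{a\in k^\times}\theta(a)\bpsi(a)$, so that $\tau(1)=-1$ and $\tau(\kappa)=g$. The following facts are standard, see \cite{de73}.
\begin{enumerate}
\item[(a)] The function $\eps_0$ is a homomorphism $R(K)\to\Lambda^\times$. It is inductive on virtual representations of dimension zero, and on all representations if the extension is unramified. For $V$ unramified, $\eps(V)=1$.
\item[(b)] We have $\eps_0(V\otimes\alpha^{\deg})=\alpha^{\dimtot V}\eps_0(V)$. Consequently $\eps_0(V|_{K_m})=\eps_0(V)^m$ for odd $m$.
\item[(c)] For a tame character $\chi$ of $K^\times$, we have $\eps_0(\chi)=\chi(\pi)\,\tau(\chi^{-1}|_{\OO^\times})$.
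\item[(d)] Let $\chi$ be a character of $F^\times$ with Swan conductor $r>0$. There is a unique $\gamma(\chi)\in F^\times/(1+\fm_F)$ such that $\chi(1+x)=\psi_F(\gamma(\chi)x)$ for $x\in\fm_F^r$. Its valuation is $-(r+1+d_F)$, where $d_F$ is the exponent of the different of $F/K$. For every tame character $\eta$, we have $\eps_0(\chi\eta)=\eta(\gamma(\chi))^{-1}\eps_0(\chi)$.
\item[(e)] For $U$ semisimple with Artin conductor $a(U)$, we have $\eps(U)\eps(U^\vee)=\det U(-1)\,q^{a(U)}$.
\end{enumerate}
We also use the Hasse--Davenport relation: passing from $k$ to its extension of degree $m$ raises $-\tau(\theta)$ to the $m$-th power.

\sssec{}
An orthogonal $\ell$-adic representation $V$ of a profinite group has a class $\sw(V)=1+\sw_1(V)+\sw_2(V)$ in mod $2$ cohomology truncated above degree $2$, see \cite[\S1]{sa12}. It is multiplicative on orthogonal sums, and $\sw(\omega_d)=1+\{d\}$. For a quadratic form, we put $\hw\langle d_1,\dots,d_r\rangle=\prod(1+\{d_i\})$, with the same truncation.

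Fix $\sqrt q\in\Lambda$. For a representation of $\on{Gal}(\bar K/K)$, set $W(V)=\eps(V^{\rm ss})\,q^{-a(V^{\rm ss})/2}$.

\begin{lem}\label{lem:deligne}
For $V$ orthogonal, $W(V)$ depends only on $\sw(V)$.
\end{lem}

\begin{proof}
We claim that $W(V)=W(\det V)(-1)^{\sw_2(V)}$, where $H^2(K,\bbZ/2)=\bbZ/2$. For $V$ of finite image, this is Deligne's theorem \cite{de76}.

Suppose that $U\subset V$ is an isotropic subrepresentation. The double cover defining $\sw_2$, restricted to the parabolic subgroup fixing $U$, is pulled back from the Levi quotient. Hence $\sw(V)=\sw(U^\perp/U)\sw(U\oplus U^\vee)$. By \cite[\S1]{sa12}, $\sw_2(U\oplus U^\vee)$ is the obstruction to extracting a square root of $\det U$. This obstruction vanishes if and only if $\det U(-1)=1$, while $W(U\oplus U^\vee)=\det U(-1)$ by (e).

By induction, we may therefore assume that $V$ has no nonzero isotropic subrepresentation. It is then a sum of irreducible orthogonal representations. On each of them, inertia has finite image and a power of Frobenius acts by a scalar, which must be $\pm1$. So $V$ has finite image.
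\end{proof}

\ssec{Germs and their Gauss sums}

\sssec{}
A \emph{germ} is an element $f\in\OO\{x\}$ with $f\equiv\pi\bmod\fm^2$ whose Milnor algebra has finite length. We allow $n=0$, in which case $f=\pi$ and, by convention, $\Phi(\pi)=\Lambda$.

\begin{lem}\label{lem:determinacy}
Let $f$ be a germ. For $N\gg0$, every polynomial $f'\equiv f\bmod\fm^N$ is a germ with the same $J$, the same $\delta$, and $\Phi(f')\simeq\Phi(f)$.
\end{lem}

\begin{proof}
The ideal $\mathfrak a=(f,\partial_1f,\dots,\partial_nf)$ contains a power of $\fm$, which gives the first two assertions. Consider the equation $(1+y_0)f'(x+y)=f(x)$ in the unknowns $y_0,\dots,y_n$. Its Jacobian ideal at $0$ is $\mathfrak a$, and $0$ is a solution modulo $\fm\mathfrak a^2$. By Tougeron's implicit function theorem (see \cite[\S5]{ar69}), there is a solution with $y_i\in\fm\mathfrak a\subset\fm^2$. So $f$ and $f'$ define isomorphic henselian $S$-schemes.
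\end{proof}

We may thus take all germs to be polynomials.

\begin{lem}\label{lem:gauss}
The sum $\GG(f)$ is independent of $\lambda$ and equals $\pm g^\mu$. For odd $m$, replacing $K$ by $K_m$ raises it to the $m$-th power. Moreover, $\GG(f+z^2)=\kappa(2)^\mu\GG(f)$.
\end{lem}

\begin{proof}
Since $J$ is Gorenstein and $\lambda$ is nonzero on the socle, the pairing $\lambda(ab)$ is perfect. Any other choice of $\lambda$ is $\lambda(u\,\cdot)$ with $u\in1+\fm J$, and such a $u$ is a square. This proves independence.

As $p$ is odd, $J$ is an orthogonal sum of modules $\OO/\pi^{m_i}$ with forms $y^2/(u_i\pi^{m_i})$, where the $u_i$ are units. The usual evaluation of quadratic Gauss sums gives
\begin{equation}\label{eq:gauss}
\GG(f)=q^{\mu/2}\prod_{m_i\text{ odd}}\frac{\kappa(u_i)\,g}{\sqrt q},\qquad \mu=\sum m_i.
\end{equation}
This shows that $\GG(f)=\pm g^\mu$, and gives the behavior under base change. Finally, replacing $f$ by $f+z^2$ preserves $J$ and multiplies $\delta$ by $2$, so it replaces each $u_i$ by $2u_i$.
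\end{proof}

\section{The suspension operator}\label{sec:Sigma}

This section involves only local fields. We attach an element $c_\theta$ to each wild character $\theta$. It is a form of the refined Swan conductor, and its role in twisting formulas goes back to Deligne and Henniart \cite{dh81,he84}. We need a description of it in terms of Eisenstein polynomials, which we prove directly.

\ssec{Eisenstein polynomials and wild characters}

\sssec{}
Let $L$ be a finite extension of the maximal unramified extension $K^{\rm nr}$, Galois over $K$, with normalized valuation $v$. Let $\Gamma$ be the image of $W_K$ in $\on{Gal}(L/K)$. Let $I=\on{Gal}(L/K^{\rm nr})$, of order $e$, with lower ramification groups $I_j$. A \emph{jump} is an integer $j\ge1$ such that $I_j\neq I_{j+1}$.

We assume that $I$ has a central element of order $2$. This is achieved by replacing $L$ with its unique quadratic extension. Then $e$ is even. That element acts on $I_j/I_{j+1}$ by $(-1)^j$, see \cite[IV, \S2]{se79}, so every jump is even.

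Write $a\approx b$ if $a/b\in1+\fm_L$. The group $I_1$ acts trivially on $L^\times/(1+\fm_L)$. If a class $c$ in this quotient has even valuation and is fixed by $w\in\Gamma$, we set $\omega_c(w)=w(\sqrt c)/\sqrt c\in\{\pm1\}$.

\sssec{}\label{sssec:discs}
Let $w\in\Gamma$ have degree $1$. Its fixed field $M$ is totally ramified of degree $e$ over $K$, and $L=MK^{\rm nr}$. Choose a uniformizer $\varpi$ of $M$ and put
$$
E(y)=\pi\prod_{\sigma\in I}\Bigl(1-\frac{y}{\sigma\varpi}\Bigr)\in\OO[y].
$$
This is a unit multiple of an Eisenstein polynomial, and it is a germ in one variable.

For $j\geq0$, the disc $\varpi+\fm_L^{j+1}$ has stabilizer $I_j\langle w\rangle$ in $\Gamma$. Its quotient $C_j$ by $\fm_L^{j+2}$ is an affine line over $\bar k$. Let $C_j^\circ\subset C_j$ be the complement of the classes of the roots of $E$. For $y\in C_j^\circ$, the class of $E(y)$ modulo $1+\fm_L$ is well defined, and
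$$
v(E(y))=s_j:=e+|I_1|+\dots+|I_j|.
$$
Since the $|I_i|$ are odd for $i\ge1$, the number $s_j$ is even if $j=0$ or if $j$ is a jump.

\sssec{}\label{sssec:sigma-u}
Let $j$ be a jump, and use the coordinate $a$ on $C_j$ given by $y=\varpi+a\varpi^{j+1}$. The group $I_j/I_{j+1}$ acts freely by translations $a\mapsto a+a_\sigma$, and $E(y)\approx{\rm const}\cdot\prod_{\sigma\in I_j}(a-a_\sigma)$. So $E$ induces a $w$-equivariant bijection from the set of $I_j$-orbits in $C_j$ to the line $N_j=\fm_L^{s_j}/\fm_L^{s_j+1}$.

The fixed set $N_j^w$ is a one-dimensional $k$-vector space. Given a nonzero $u\in N_j^w$ and a point $y$ above it, there is a unique $\sigma_u\in I_j/I_{j+1}$ such that $\sigma_uw$ fixes $y$. If $\theta$ is a character of $I_j/I_{j+1}$ fixed by $w$, then $\theta(\sigma_u)$ does not depend on $y$.

\begin{lem}\label{lem:c}
Let $j$ be a jump and $\theta$ a nontrivial character of $I_j/I_{j+1}$. Let $\Gamma'\supset I_j$ be a subgroup of finite index of $\Gamma$, with fixed field $F$, and let $\chi$ be a character of $\Gamma'$ extending $\theta$. Then the class
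$$
c_\theta=-\gamma(\chi)\in L^\times/(1+\fm_L)
$$
depends only on $\theta$. For every $w$ of degree $1$ fixing $\theta$ and every nonzero $u\in N_j^w$, we have $c_\theta u\in k^\times$ and
\begin{equation}\label{eq:c}
\theta(\sigma_u)=\bpsi(c_\theta u).
\end{equation}
\end{lem}

\begin{proof}
We first prove \eqref{eq:c}, with $-\gamma(\chi)$ in place of $c_\theta$, under the assumption that $w\in\Gamma'$. Put $I'=I\cap\Gamma'$, $e'=|I'|$ and $\on N=\prod_{\sigma\in I'}\sigma$. Let $r$ be the Swan conductor of $\chi$, so that $e'r=|I'_1|+\dots+|I'_j|$.

\emph{Step 1.} Lift $\sigma_u$ to $I_j$ and put $w'=\sigma_uw$. The point of $C_j$ fixed by $w'$ lifts to a uniformizer $y$ of the fixed field of $w'$. The character $\chi$ is unramified over the fixed fields of $w$ and of $w'$. By class field theory, $\chi(w)=\chi(\on N\varpi)$ and $\chi(w')=\chi(\on Ny)$. Hence
$$
\theta(\sigma_u)=\chi(1+x),\qquad\text{where } 1+x=\on Ny/\on N\varpi\in F^\times.
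$$

\emph{Step 2.} We use Krasner's comparison of Eisenstein polynomials. Let $P,P'$ be the minimal polynomials of $\varpi,y$ over $F$. We have $P(y)/P(0)=\prod_{\sigma\in I'}(1-y/\sigma\varpi)$, which has valuation $e'r$. So $v(P(y))$ is divisible by $e'$. On the other hand, $P(y)=(P-P')(y)=\sum_{i<e'}d_iy^i$ with $d_i\in F$, and the nonzero terms have distinct valuations modulo $e'$. It follows that $P(y)\approx d_0=P(0)-P'(0)$, that is, $P(y)/P(0)\approx-x$. In particular $x\in\fm_F^r\smallsetminus\fm_F^{r+1}$. Since $I'\supset I_j$, we obtain
$$
u\approx-\pi\fd x,\qquad \text{where }\fd=\prod_{\sigma\in I\smallsetminus I'}\Bigl(1-\frac{\varpi}{\sigma\varpi}\Bigr).
$$

\emph{Step 3.} Put $\fd_I=\prod_{1\ne\sigma\in I}(1-\varpi/\sigma\varpi)$ and define $\fd_{I'}$ likewise, so that $\fd=\fd_I/\fd_{I'}$. Euler's identities give $\Tr_{M/K}(1/\fd_I)=1$ and $\Tr_{M/F}(1/\fd_{I'})=1$. The different of $M/K$ is generated by $\pi\fd_I/\varpi$. It follows that
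$$
\psi\bigl(\Tr_{M/K}(b/\fd_I)\bigr)=\bpsi(\pi b)\qquad\text{for }b\in\pi^{-1}\OO_M,
$$
where $\pi b$ is reduced modulo $\fm_M$. By transitivity, the different of $F/K$ has the same valuation as $\pi\fd/\pi_F$, for $\pi_F$ a uniformizer of $F$. So, with $\gamma=\gamma(\chi)$, the element $\pi\fd\gamma x$ is a unit. Taking $b=\fd\gamma x$, we get
$$
\theta(\sigma_u)=\psi\bigl(\Tr_{F/K}(\gamma x)\bigr)=\psi\bigl(\Tr_{M/K}(\gamma x/\fd_{I'})\bigr)=\bpsi(\pi\fd\gamma x)=\bpsi(-\gamma u).
$$

\emph{Step 4.} The class $\gamma(\chi)$ is unchanged if $F$ is replaced by an unramified extension. Given two pairs $(\Gamma',\chi)$, we may therefore replace $K$ by some $K_m$ and assume that the two subgroups share an element $w$ of degree $1$. The formula just proved, for all $u$ in the line $N_j^w$, then forces the two classes $\gamma(\chi)$ to agree. Finally, if $w$ has positive degree and fixes $\theta$, then $\theta$ extends to $I_j\langle w\rangle$. So a pair $(\Gamma',\chi)$ with $w\in\Gamma'$ always exists.
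\end{proof}

It follows that $c_\theta$ has even valuation, that $\theta\mapsto c_\theta$ is $\Gamma$-equivariant, and that $c_\theta$ is unchanged when $K$ is replaced by $K_m$.

\ssec{The operator and its effect on epsilon factors}

\sssec{}\label{sssec:def-Sigma}
Let $V$ be a semisimple representation of $\Gamma$. For a character $\theta$ of $I_j/I_{j+1}$, let $V_\theta$ be the $\theta$-isotypic part of $V^{I_{j+1}}$. Then $V=\bigoplus V_\theta$, where $\theta$ runs over all characters for $j=0$ (the \emph{tame} ones) and over the nontrivial characters for $j\ge1$ (the \emph{wild} ones). We define a tame character $\eta_\theta$ of the stabilizer $\Gamma_\theta$ as follows.
\begin{itemize}
\item If $\theta$ is wild, $\eta_\theta(w)=\omega_{c_\theta}(w)\,(-g)^{\deg w}$.
\item If $\theta$ is tame and $\Gamma_\theta=\Gamma$, class field theory identifies $\theta$ with a character of $k^\times$. We put
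$$
\eta_\theta=\omega_{-\pi}\cdot\alpha_\theta^{\deg},\qquad \alpha_\theta=-g\,\tau(\theta^{-1})/\tau(\theta^{-1}\kappa).
$$
For a general tame $\theta$, we use this formula over the fixed field $K_m$ of $\Gamma_\theta$.
\end{itemize}
Summing over representatives of the $\Gamma$-orbits, we have $V=\bigoplus\Ind_{\Gamma_\theta}^\Gamma V_\theta$. We define
$$
\Sigma V=\bigoplus\Ind_{\Gamma_\theta}^{\Gamma}(V_\theta\otimes\eta_\theta).
$$

\sssec{}\label{sssec:Sigma-props}
By Hasse--Davenport, $\Sigma$ commutes with restriction to $K_m$. Note that $\alpha_1=1$ and $\alpha_\kappa=\kappa(-1)q$. Hence the part of $\Sigma V$ on which inertia acts by $\kappa$ is $V^{\ur}\otimes\omega_{-\pi}$, while $(\Sigma V)^{\ur}=V_\kappa\otimes\omega_\pi\otimes q^{\deg}$. In particular,
\begin{equation}\label{eq:Sigma-ur}
t(\Sigma V)=q\,t(V\otimes\omega_\pi).
\end{equation}

\begin{prop}\label{prop:eps-Sigma}
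We have $\dimtot\Sigma V=\dimtot V$ and $\eps_0(\Sigma V)=(-g)^{\dimtot V}\eps_0(V)$.
\end{prop}

\begin{proof}
The first assertion holds because the $\eta_\theta$ are tame. For the second, we may assume that $V=\Ind V_\theta$ is irreducible.

If $\theta$ is tame, then $V_\theta$ is a character of some $K_m^\times$, and $\dimtot V=m$. By \ref{sssec:eps}(c), since $\omega_{-\pi}(\pi)=1$, twisting by $\eta_\theta$ multiplies $\eps_0(V_\theta)$ by the negative of the quadratic Gauss sum of $K_m$. This is $(-g)^m$.

Suppose that $\theta$ is wild. The group $I_j/\ker\theta$ is central in $\Gamma_\theta/\ker\theta$. Apply Brauer's theorem to the latter group and take $\theta$-isotypic parts. This writes $V_\theta$ as an integral combination of representations induced from pairs $(\Gamma',\chi)$ as in Lemma \ref{lem:c}. Fix such a pair, with field $F$ of residue degree $f_F$ over $K$, and let $\gamma=\gamma(\chi)$. On $F^\times$, the character $\eta_\theta$ is the product of the Hilbert symbol $(-\gamma,\cdot)_F$ and $(-g)^{f_Fv_F(\cdot)}$. As $(-\gamma,\gamma)_F=1$, properties (a) and (d) give
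$$
\frac{\eps_0(\Ind_F^K\chi\eta_\theta)}{\eps_0(\Ind_F^K\chi)}=\eta_\theta(\gamma)^{-1}=(-g)^{f_F(r+1+d_F)}.
$$
The exponent is the Artin conductor of $\Ind_F^K\chi$, which is also its total dimension.
\end{proof}

\section{Suspension of vanishing cycles}\label{sec:susp}

We now identify $\Phi(f+z^2)$ with $\Sigma\Phi(f)$. The regularity of $X$ enters through Gabber's absolute purity theorem \cite{fu02}.

\ssec{An adjunction formula}

\begin{prop}\label{prop:adj}
For any two germs $f$ and $f'$, we have
$$
\bigl\langle\Phi(f+z^2),\Phi(f')\bigr\rangle=\bigl\langle\Phi(f),\Phi(f'-z^2)\bigr\rangle.
$$
\end{prop}

\begin{proof}
Let $T$ be an $S$-scheme of finite type and $o$ a $k$-point of its special fiber. Let $h(T)$ be the trace of $\Fr$ on the local cohomology $\RG_o(T^{\rm sh},\Lambda)$ of the strict henselization at $o$. It depends only on the henselization of $T$. If $T$ is regular of dimension $d$ at $o$, then $h(T)=q^d$ by purity.

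\emph{Step 1.} Consider the classes $a_T=[\RG_o(T_{\bar k},\Lambda)]$ and $\Psi_T=[\RG_o(T_{\bar k},R\Psi\Lambda)]$ in $R(K)$. The first is unramified. Let $i$ and $j$ be the inclusions of the special and generic fibers. We use the triangle $j_!\Lambda\to\Lambda\to i_*\Lambda$ and the identity $i^!j_!\Lambda=\RG(I_K,R\Psi\Lambda)[-1]$. For any representation $A$, the trace of $\Fr$ on $\RG(I_K,A)$ is $(1-q)t(A)$. Therefore
\begin{equation}\label{eq:h}
h(T)=t(a_T)+(q-1)\,t(\Psi_T).
\end{equation}

\emph{Step 2.} Let $X\subset\bbA^n_S$ and $X'\subset\bbA^{n'}_S$ be defined by $f$ and $f'$, and pointed at the origin. Put $\varphi=(-1)^{n-1}\Phi(f)$ and $\varphi'=(-1)^{n'-1}\Phi(f')$. Then $\Psi_X=a_X+\varphi$, which holds for $n=0$ too. So \eqref{eq:h} reads
$$
q^n=q\,t(a_X)+(q-1)\,t(\varphi),
$$
and similarly for $X'$. Let $T=X\times_SX'$. The K\"unneth formulas for local cohomology and for nearby cycles \cite[4.7]{il94} give $a_T=a_Xa_{X'}$ and $\Psi_T=\Psi_X\Psi_{X'}$. Substitute these in \eqref{eq:h} and compare with the product of the identities for $X$ and $X'$. With $d=n+n'$, the result is
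\begin{equation}\label{eq:hT}
q\,h(T)=q^{d}+(q-1)\langle\varphi,\varphi'\rangle.
\end{equation}

\emph{Step 3.} Let $H\subset\bbA_S^d\times\bbP^1$ be the hypersurface $\beta_0f+\beta_1f'=0$, pointed at $o'=(o,[1:-1])$. Its projection to $\bbA^d_S$ is a $\bbP^1$-bundle over $T$ and an isomorphism elsewhere. So the direct image of $\Lambda$ is an extension of $\Lambda_T(-1)[-2]$ by $\Lambda$. Hence the trace of $\Fr$ on the cohomology of $H$ with supports in the line $\{o\}\times\bbP^1$ is $q^{d+1}+q\,h(T)$.

The equation of $H$ is congruent to $(\beta_0+\beta_1)\pi$ modulo the square of the ideal of this line. So $H$ is regular along the line, except at $o'$. The complement of $o'$ in the line is a copy of $\bbA^1_k$, of codimension $d$ in $H$. By purity, the same trace is also equal to $h(H)+q^d$. Together with \eqref{eq:hT}, this yields
$$
h(H)=q^{d+1}+(q-1)\langle\varphi,\varphi'\rangle.
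$$

\emph{Step 4.} The hypersurfaces attached to the pairs $(f+z^2,f')$ and $(f,f'-z^2)$ are
$$
f+\beta f'+z^2=0\qquad\text{and}\qquad f+\beta f'-\beta z^2=0,
$$
near $\beta=-1$. As $p$ is odd, $-\beta$ is a square in the henselian local ring at that point. Rescaling $z$ identifies the two henselizations, and Step 3 gives the assertion.
\end{proof}

\ssec{The curves $z^2=E(y)$}

Let $w$, $\varpi$ and $E$ be as in Section \ref{sssec:discs}. The first step below is an instance of the decomposition of a hyperelliptic curve by clusters of roots, as in \cite{ddmm}.

\begin{prop}\label{prop:curve}
Let $B=\Phi(E-z^2)$. For every semisimple representation $V$ of $\Gamma$, we have
$$
\langle V,B\rangle=q\,\tr\bigl(w\mid(\Sigma V)^{\ram}\bigr).
$$
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\LL$ be the Kummer sheaf of $\sqrt E$ on $\bbA^1_K$, extended by zero at the roots. Then $-B$ is the class of the stalk of $R\Psi\LL$ at the origin.

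Over $\OO_L$, blow up the origin. Then repeatedly blow up every point of the special fiber lying on two of the sections $y=\sigma\varpi$. The exceptional locus is a tree of lines, namely the $\Gamma$-conjugates of the $C_j\cup\{\infty\}$ with $I_j\neq1$. The special fiber and the sections form a normal crossing divisor, along which $\LL$ is tame. The sheaf $R\Psi\LL$ on the tree is therefore as follows.
\begin{itemize}
\item On $C_j^\circ$, it is the Kummer sheaf $\LL_j$ of the leading term of $E$.
\item It vanishes at the points lying on the sections.
\item At a node, its stalk is the cohomology of $\mathbb G_m$ with coefficients in the Kummer sheaf of the $m$-th power of the coordinate. Here $m$ is the number of roots in the disc bounded by the node. At the point $\infty$ of $C_j$, we have $m=|I_j|$. This is odd for $j\geq1$, so the stalk vanishes.
\item At the point $\infty$ of $C_0$, the function $E$ is the product of $\nu y^e$ and a unit with value $1$, where $\nu=\pi/\on N_{M/K}\varpi\in\OO^\times$. The stalk has class $\omega_\nu\otimes(1-\Lambda(-1))$.
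\end{itemize}
Put $B_j=[\RG_c(C_j^\circ,\LL_j)]$. If $j\ge1$ is not a jump, then $C_j^\circ=\mathbb G_m$ and $B_j=0$. For the remaining $j$, the number $s_j$ is even, so $B_j$ is a virtual representation of $I_j\langle w\rangle$. Proper base change gives
$$
-B=\omega_\nu\otimes(1-\Lambda(-1))+\sum_j\Ind_{I_j\langle w\rangle}^\Gamma B_j.
$$
By Frobenius reciprocity and Grothendieck's trace formula,
\begin{equation}\label{eq:tj}
t_j:=t(V\otimes\Ind B_j)=\frac1{|I_j|}\sum_{\sigma\in I_j}\ \sum_{\substack{y\in C_j^\circ\\ \sigma wy=y}}\tr(\sigma w\mid V)\,\omega_{E(y)}(\sigma w).
\end{equation}

\emph{Step 2.} Let $j$ be a jump. Group the points $y$ according to $u=E(y)$. By Section \ref{sssec:sigma-u},
$$
t_j=\sum_{\theta}\tr(w\mid V_\theta)\sum_{0\neq u\in N_j^w}\theta(\sigma_u)\,\omega_u(w),
$$
where $\theta$ runs over the characters of $I_j/I_{j+1}$ fixed by $w$. We have $\omega_{au}(w)=\kappa(a)\omega_u(w)$ for $a\in k^\times$. So the inner sum vanishes for $\theta=1$. For $\theta\ne1$, it equals $\omega_{c_\theta}(w)\,g$ by \eqref{eq:c}. Thus $-t_j=\sum_{\theta\ne1}\eta_\theta(w)\tr(w\mid V_\theta)$.

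\emph{Step 3.} Let $j=0$ and write $y=a\varpi$. Then $E(y)\approx\pi(1-s)$ with $s=a^e$. The point $a=0$ contributes $t(V\otimes\omega_\pi)$ to \eqref{eq:tj}. The group $I/I_1$ acts freely on the other points, and the orbits fixed by $w$ correspond to $s\in k\smallsetminus\{0,1\}$.

If $\sigma w$ fixes $a$, then $\theta(\sigma)=\theta(s)$ for every tame $\theta$ fixed by $w$. This follows as in Step 1 of Lemma \ref{lem:c}, because $\on Ny/\on N\varpi\approx s$. In particular, $\omega_{E(y)}(\sigma w)=\omega_\pi(w)\kappa(s)\kappa(1-s)$. After the substitution $s\mapsto1/s$, we find
$$
-t_0=-t(V\otimes\omega_\pi)+\omega_{-\pi}(w)\sum_\theta\beta_\theta\tr(w\mid V_\theta),\qquad
\beta_\theta=-\sum_{s\ne0,1}\theta^{-1}(s)\kappa(1-s).
$$
The relation between Gauss and Jacobi sums gives $\beta_\theta=\alpha_\theta$ for $\theta\neq\kappa$. Also $\beta_\kappa=\kappa(-1)$, so the term $\theta=\kappa$ cancels $-t(V\otimes\omega_\pi)$.

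\emph{Step 4.} We have $\omega_{-\pi}(w)=(\on N_{M/K}\varpi,-\pi)_K=\kappa(\nu)$. Adding up the contributions, we obtain
$$
t(V\otimes B)=\tr\bigl(w\mid(\Sigma V)^{\ram}\bigr)+(q-1)\kappa(\nu)\,t(V).
$$
For $V=\Lambda$, this says that $t(B)=q\kappa(\nu)$. The assertion now follows from the definition of $\langle V,B\rangle$.
\end{proof}

\ssec{Proof of Theorem \ref{thmC}}

Let $V$ and $V'$ be the semisimplifications of $\Phi(f)$ and $\Phi(f+z^2)$. Choose $L$ so large that both are representations of $\Gamma$.

First apply Proposition \ref{prop:adj} with $f'=\pi$. Since $\Phi(\pi-z^2)=\omega_\pi$, we get $t(V')=q\,t(V\otimes\omega_\pi)$. By \eqref{eq:Sigma-ur}, this is $t(\Sigma V)$.

Next let $w\in\Gamma$ have degree $1$, and take $f'=E$. We have $\Phi(E)=\Ind_M^K1-1$, so that
$$
\langle V',\Phi(E)\rangle=q\bigl(\tr(w\mid V')-t(V')\bigr)=q\tr(w\mid V'^{\,\ram}).
$$
Propositions \ref{prop:adj} and \ref{prop:curve} then give $\tr(w\mid V'^{\,\ram})=\tr(w\mid(\Sigma V)^{\ram})$.

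Thus $V'$ and $\Sigma V$ have the same traces on elements of degree $1$. The same argument over $K_m$ treats the elements of degree $m$. Hence $V'=\Sigma V$ in $R(K)$, and Proposition \ref{prop:eps-Sigma} completes the proof. \qed

\section{Even relative dimension and the main formula}\label{sec:final}

In this section we compute the Stiefel--Whitney class of a hypersurface in terms of a residue form. The comparison is a variant of Saito's \cite{sa12}, who also works with the universal hypersurface. Passing from a germ to a projective hypersurface follows \cite[Expos\'e XVI]{sga7}.

\ssec{Globalization}

\begin{lem}\label{lem:global}
Let $f$ be a germ in $n\geq1$ variables. After replacing $K$ by $K_m$, for any sufficiently large $m$, we may replace $f$ as in Lemma \ref{lem:determinacy} by a polynomial
$$
F=x_1^D+\dots+x_n^D+(\text{terms of degree}<D),\qquad D\ge4,\quad p\nmid D,
$$
whose projective closure $Y\subset\bbP^n_S$ is smooth over $S$ away from the origin of the special fiber. For $n\geq 2$, we then have $\Phi(f)^{\ram}=H^{n-1}(Y_{\bar K},\Lambda)^{\ram}$ in $R(K)$.
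\end{lem}

\begin{proof}
Take $N\ge2$ as in Lemma \ref{lem:determinacy} and $D\ge N+2$ prime to $p$. Truncate $f$ below degree $N$. Then add $\sum x_i^D$ and a polynomial $h$ involving only the degrees $N,\dots,D-1$. The closure $Y$ is smooth at infinity.

At a nonzero point of $\bar k^n$, the $1$-jet of $h$ can be prescribed arbitrarily. So being singular at that point imposes $n+1$ conditions on $h\bmod\pi$. The bad $h\bmod\pi$ therefore lie in a proper closed subset, whose complement has points over the residue field of $K_m$ for all large $m$. For a good $h$, the generic fiber is smooth too, since $Y$ is proper and $J$ has finite length.

The last assertion follows from the exact sequence of vanishing cycles, because $H^*(Y_{\bar k})$ and the $H^i(Y_{\bar K})$ with $i\neq n-1$ are unramified.
\end{proof}

\sssec{}\label{sssec:res}
For any $F$ of this shape, with coefficients in an $\OO$-algebra $R$, the algebra $A=R[x]/(\partial_1F,\dots,\partial_nF)$ is finite free over $R$. We use the residue functional $\Res:A\to R$, see \cite{ss75}. It commutes with base change, and the pairing $\Res(hh')$ is perfect. If $a\in R^n$ and $\partial_iF=\sum_jb_{ij}(x_j-a_j)$, then
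\begin{equation}\label{eq:res}
\Res\bigl(\det(b_{ij})\bigr)=1.
\end{equation}
Define a quadratic form on $A$ by $Q_F(h)=\Res(Fh^2)$.

\begin{lem}\label{lem:disc}
Let $F$ be as in Lemma \ref{lem:global}, and diagonalize $Q_F$ over $\OO$ as $\langle u_1\pi^{m_1},u_2\pi^{m_2},\dots\rangle$ with $u_i\in\OO^\times$. Then formula \eqref{eq:gauss} holds with these $u_i$ and $m_i$.
\end{lem}

\begin{proof}
We have $J=A/FA$, since the origin is the only singular point. Define $\lambda(h)=\Res(h/F)\bmod\OO$. Take the matrix $C$ of Section \ref{sssec:def-G} with polynomial entries, and let $b$ be its lower right $n\times n$ block. By Cramer's rule, $\pi\det C=F\det b$ in $A$. By \eqref{eq:res} over $k$, we have $\Res(\det b)\equiv1\bmod\pi$. Hence $\lambda(\delta)=\pi^{-1}$.

The dual lattice of $A$ for $Q_F$ is $F^{-1}A$, and $\lambda(h^2)=Q_F(h/F)$ modulo $\OO$. So $J\simeq F^{-1}A/A$ is the orthogonal sum of the modules $\OO/\pi^{m_i}$ with the forms $y^2/(u_i\pi^{m_i})$.
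\end{proof}

\ssec{The Stiefel--Whitney class of a hypersurface}

\begin{prop}\label{prop:sw}
Let $n\equiv3\bmod4$, let $F$ and $Y$ be as in Lemma \ref{lem:global}, and let $V=H^{n-1}(Y_{\bar K},\Lambda)(\frac{n-1}2)$. Then
$$
W(V)=\kappa(-2)^\mu\,q^{-\mu/2}\,\GG(F).
$$
\end{prop}

\begin{proof}
\emph{Step 1.} Let $T$ be the affine space over $K$ of all polynomials $\sum x_i^D+(\text{terms of degree}<D)$. Let $U\subset T$ be the locus where the hypersurface is smooth. Over $U$, we have an orthogonal local system $\mathcal V$ with fiber $V$ at $F$, and a nondegenerate quadratic bundle $\mathcal Q$ with fiber $Q_F$. Consider the class
$$
\xi=\sw(\mathcal V)\cdot\hw(2\mathcal Q)^{-1}
$$
in the truncated mod $2$ cohomology of the function field $K(T)$. It is unramified along $U$.

\emph{Step 2.} We show that $\xi$ is unramified along $T\smallsetminus U$. The pairs consisting of a polynomial and a singular point of its zero locus form an irreducible variety of dimension $\dim T-1$. Since $D\geq4$, the polynomials with a degenerate singular point or with two singular points form a set of codimension at least $2$. So $T\smallsetminus U$ is an irreducible divisor, and its generic member has a single singular point, which is nondegenerate.

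Let $R$ be the henselization of $T$ at the generic point of this divisor. The singular point lifts to a critical point $a\in R^n$. Near $a$, the Morse lemma puts the universal polynomial in the form $c+\sum a_ix_i^2$, with $a_i\in R^\times$. Put $d=c\prod a_i$.

Over the fraction field of $R$, the Picard--Lefschetz formula \cite[Expos\'e XV]{sga7} splits $\mathcal V$ orthogonally into the line of the vanishing cycle and an unramified complement. The Galois action on this line is the action on the primitive cohomology of the quadric $cx_0^2+\sum a_ix_i^2=0$. As $4$ divides $n+1$, it is the character $\omega_d$, see \cite[Expos\'e XII]{sga7}.

On the other side, the point $a$ splits the algebra $A$ over $R$ as $R\times A'$, and the universal polynomial is invertible in $A'$. So $\mathcal Q$ is unimodular on $A'$. By \eqref{eq:res}, the residue of the idempotent of the factor $R$ is the inverse of the Hessian at $a$. The Hessian is $2^n\prod a_i$ up to squares. Hence $2\mathcal Q$ is the orthogonal sum of $\langle d\rangle$ and a unimodular form. The two factors $1+\{d\}$ cancel in $\xi$, which is therefore unramified.

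\emph{Step 3.} A class that is unramified along every divisor of an affine space is constant \cite[Theorem 10.1]{gms03}. So $\xi$ comes from $K$. For a regular local ring, $H^1$ and $H^2$ with coefficients in $\bbZ/2$ inject into those of the fraction field. We can thus specialize this identity at any point of $U(K)$.

At the polynomial $\sum x_i^D+1$, the representation is unramified and the form is unimodular over $\OO$. Since $H^2(k,\bbZ/2)=0$, we get $\xi=1+\{u\}$ for some $u\in\OO^\times$. Specializing at $F$, and using the notation of Lemma \ref{lem:disc}, we obtain
$$
\sw(V)=\sw\Bigl(\omega_u\oplus\bigoplus_i\omega_{2u_i\pi^{m_i}}\Bigr).
$$
By Lemma \ref{lem:deligne}, the two representations have the same root number $W$. An unramified character contributes $1$. For odd $m_i$, property \ref{sssec:eps}(c) gives $W(\omega_{2u_i\pi^{m_i}})=\kappa(-2u_i)g/\sqrt q$. The number of odd $m_i$ has the parity of $\mu$, so the assertion follows from Lemma \ref{lem:disc}.
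\end{proof}

\ssec{Proof of Theorem \ref{thmA}}

\sssec{}
By Theorems \ref{thmC} and \ref{thm:DM}, replacing $f$ by $f+z^2$ multiplies the left-hand side of the formula by $(-g)^\mu$. By Lemma \ref{lem:gauss}, it has the same effect on the right-hand side. We may therefore assume that $n\equiv3\bmod4$.

For odd $m$, replacing $K$ by $K_m$ raises both sides to the $m$-th power. So it suffices to prove the formula over $K_m$ for all large odd $m$. We may thus assume that Lemma \ref{lem:global} applies to both $f$ and $f+z^2$, with hypersurfaces $Y$ and $Y'$. Write $\Phi=\Phi(f)$.

\sssec{}
Let $V$ be as in Proposition \ref{prop:sw}. Then $\Phi^{\ram}=V^{\ram}(-\frac{n-1}2)$. By \ref{sssec:eps}(a) and (b),
$$
\eps_0(\Phi^{\ram})=W(V)\,q^{n\dimtot(\Phi^{\ram})/2}.
$$

\sssec{}
To handle $\Phi^{\ur}$, we use Theorem \ref{thmC} once more. As $n$ is odd, $H^n(Y'_{\bar K},\Lambda)$ carries a perfect alternating pairing with values in $\Lambda(-n)$. Let $H'$ be the direct summand on whose semisimplification inertia acts by $\kappa$. Since $\kappa$ is self-dual, the pairing is perfect on $H'$. By Lemma \ref{lem:global} and Section \ref{sssec:Sigma-props}, the class of $H'\otimes\omega_{-\pi}$ is $\Phi^{\ur}$. So $\Phi^{\ur}$ has even dimension, and
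$$
\eps_0(\Phi^{\ur})=\det(-\Fr\mid\Phi^{\ur})=q^{n\dim(\Phi^{\ur})/2}.
$$

\sssec{}
Multiply the two formulas, and use Theorem \ref{thm:DM} and Proposition \ref{prop:sw}. We obtain
$$
\eps_0(\Phi)=W(V)\,q^{n\mu/2}=\kappa(2)^\mu\bigl(\kappa(-1)\,q^{(n-1)/2}\bigr)^\mu\,\GG(f).
$$
Since $n\equiv3\bmod 4$, we have $\kappa(2)^\mu=\kappa(2)^{n\mu}$ and $\kappa(-1)q^{(n-1)/2}=(-g)^{n-1}$. This is the desired formula. \qed

\ssec{Proof of Theorem \ref{thmB}}

The exact sequence of vanishing cycles gives
$$
H^*(X_{\bar K},\Lambda)=H^*(X_{\bar k},\Lambda)+(-1)^{n-1}\sum_{x\in Z}\Ind\Phi_x
$$
in $R(K)$, where each induction is from an unramified extension. The first formula follows from \ref{sssec:eps}(a) and Theorem \ref{thmA}.

Now let $X_K$ be a geometrically connected curve. By Lemma \ref{lem:gauss}, each $\eps_x$ is a power of $q$ up to sign. Since $X$ is regular, $H^1(X_{\bar k},\Lambda)$ is the space of inertia invariants of $H^1(X_{\bar K},\Lambda)$. This is the local invariant cycle theorem for curves, see \cite[Expos\'e IX]{sga7}. The first formula therefore becomes
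$$
\eps\bigl(H^1(X_{\bar K},\Lambda)\bigr)=\frac{-q}{\det(-\Fr\mid H^2(X_{\bar k},\Lambda))}\prod_{x\in Z}\eps_x.
$$
The group $H^2(X_{\bar k},\Lambda)(1)$ is the permutation representation on the geometric components of the special fiber. Each Frobenius orbit contributes a factor $-1$ to $\det(-\Fr)$, so the denominator has sign $(-1)^c$. Taking signs gives the root number. \qed

\begin{thebibliography}{DDMM}

\bibitem[Ar69]{ar69} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem[BP22]{bp22} D.~Beraldo, M.~Pippi, \emph{Non-commutative intersection theory and unipotent Deligne--Milnor formula}, arXiv:2211.11717.
\bibitem[BP24]{bp24} D.~Beraldo, M.~Pippi, \emph{Proof of the Deligne--Milnor conjecture}, arXiv:2410.02327.
\bibitem[BP25]{bp25} D.~Beraldo, M.~Pippi, \emph{Categorification of the localized intersection product and Bloch conductor formula}, arXiv:2511.10527.
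\bibitem[Bi17]{bi17} M.~Bisatt, \emph{Explicit root numbers of abelian varieties}, arXiv:1711.09961.
\bibitem[Bi21]{bi21} M.~Bisatt, \emph{Root number of the Jacobian of $y^2=x^p+a$}, arXiv:2102.05720.
\bibitem[Bl87]{bl87} S.~Bloch, \emph{Cycles on arithmetic schemes and Euler characteristics of curves}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[De73]{de73} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349 (1973).
\bibitem[De76]{de76} P.~Deligne, \emph{Les constantes locales de l'\'equation fonctionnelle de la fonction $L$ d'Artin d'une repr\'esentation orthogonale}, Invent. Math. 35 (1976).
\bibitem[DH81]{dh81} P.~Deligne, G.~Henniart, \emph{Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. 64 (1981).
\bibitem[DDMM]{ddmm} T.~Dokchitser, V.~Dokchitser, C.~Maistret, A.~Morgan, \emph{Arithmetic of hyperelliptic curves over local fields}, arXiv:1808.02936.
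\bibitem[EL77]{el77} D.~Eisenbud, H.~Levine, \emph{An algebraic formula for the degree of a $C^\infty$ map germ}, Ann. of Math. 106 (1977).
\bibitem[Fu11]{fu11} L.~Fu, \emph{A Thom--Sebastiani theorem in characteristic $p$}, arXiv:1105.5210.
\bibitem[Fuj02]{fu02} K.~Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Adv. Stud. Pure Math. 36 (2002).
\bibitem[GMS03]{gms03} S.~Garibaldi, A.~Merkurjev, J.-P.~Serre, \emph{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. 28, AMS (2003).
\bibitem[He84]{he84} G.~Henniart, \emph{Galois $\eps$-factors modulo roots of unity}, Invent. Math. 78 (1984).
\bibitem[Il94]{il94} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).
\bibitem[Il17]{il17} L.~Illusie, \emph{Around the Thom--Sebastiani theorem}, with an appendix by W.~Zheng, arXiv:1604.07004.
\bibitem[Ko02]{ko02} S.~Kobayashi, \emph{The local root number of elliptic curves with wild ramification}, Math. Ann. 323 (2002).
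\bibitem[La87]{la87} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).
\bibitem[Me21]{me21} L.~Melninkas, \emph{Root numbers of $5$-adic curves of genus two having maximal ramification}, arXiv:2102.07745.
\bibitem[Or06]{or06} D.~Orlov, \emph{Triangulated categories of singularities and equivalences between Landau--Ginzburg models}, Sb. Math. 197 (2006).
\bibitem[Ro96]{ro96} D.~Rohrlich, \emph{Galois theory, elliptic curves, and root numbers}, Compositio Math. 100 (1996).
\bibitem[Sa12]{sa12} T.~Saito, \emph{The second Stiefel--Whitney class of $\ell$-adic cohomology}, arXiv:1012.1922.
\bibitem[SS75]{ss75} G.~Scheja, U.~Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. 278/279 (1975).
\bibitem[Se79]{se79} J.-P.~Serre, \emph{Local fields}, Grad. Texts in Math. 67, Springer (1979).
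\bibitem[Se84]{se84} J.-P.~Serre, \emph{L'invariant de Witt de la forme $\Tr(x^2)$}, Comment. Math. Helv. 59 (1984).
\bibitem[SGA7]{sga7} A.~Grothendieck, P.~Deligne, N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique}, Lecture Notes in Math. 288 and 340.
\bibitem[Ta20]{ta20} D.~Takeuchi, \emph{Symmetric bilinear forms and local epsilon factors of isolated singularities in positive characteristic}, arXiv:2010.11022.
\bibitem[TV22]{tv22} B.~To\"en, G.~Vezzosi, \emph{Trace and K\"unneth formulas for singularity categories and applications}, arXiv:1710.05902.

\end{thebibliography}

\end{document}
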